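# Almost finiteness of non-free actions in finite dimension, and a non-classifiable amenable odometer

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ortega and Scarparo proved that Cantor minimal dihedral systems and essentially free amenable odometers are almost finite. We show that an action of any countably infinite amenable group on any finite-dimensional compact metrizable space is almost finite if and only if it is essentially free. We then show that essential freeness cannot be weakened to topological freeness, even if one asks only for a classifiable crossed product. We construct a topologically free odometer of a 3-generated elementary amenable group whose crossed product is simple but has perforated $K_0$, and so is not $\mathcal Z$-stable. The same example gives a negative answer to a question of Abért, Jaikin-Zapirain and Nikolov on rank gradient.

## 1. Introduction

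### Definitions

Let a countably infinite amenable group $G$ act on a nonempty compact metric space $X$. Let $\mathcal M$ be the compact set of invariant Borel probability measures. A Borel set is *null* if it has measure zero for every $\mu\in\mathcal M$.

The action is *essentially free* if $\operatorname{Fix}(g)$ is null for all $g\ne1$. It is *topologically free* if these sets have empty interior. It has the *small boundary property* if the open sets with null boundary form a base. An *odometer* is the action on $\varprojlim G/\Gamma_n$, where $(\Gamma_n)$ is a strictly decreasing chain of finite index subgroups.

For $K$ closed and $V$ open, write $K\prec V$ if there are open sets $U_1,\dots,U_m$ covering $K$ and elements $g_i\in G$ such that the $g_iU_i$ are pairwise disjoint subsets of $V$. The action has *comparison* if $K\prec V$ whenever $\mu(K)<\mu(V)$ for all $\mu\in\mathcal M$.

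An *open castle* is a finite family $(V_i,S_i)$, with $V_i$ open and *shapes* $S_i\subset G$ finite, whose *levels* $sV_i$ ($s\in S_i$) are pairwise disjoint. Following Kerr [K], the action is *almost finite* if for every nonempty finite $R\subset G$, every $\delta>0$ and every $n\ge1$ there is an open castle such that:

- **(AF1)** all levels have diameter less than $\delta$, and $|RS_i\triangle S_i|<\delta|S_i|$;
- **(AF2)** $X\setminus\bigcup_iS_iV_i\prec\bigcup_iS_i'V_i$ for some $S_i'\subset S_i$ with $|S_i'|<|S_i|/n$.

### Previous results

Ortega and Scarparo [OS] proved almost finiteness for two families of essentially free Cantor actions: minimal actions of $\mathbb Z\rtimes\mathbb Z_2$, and essentially free odometers of amenable groups. They noted that the crossed products of these odometers are classifiable. Li and Ma [LM] treated locally finite-by-virtually $\mathbb Z$ groups.

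Gardella, Geffen, Gesing, Kopsacheilis and Naryshkin [G+] showed that an essentially free action is almost finite if and only if it has the small boundary property and comparison. Glasner and Liu [GL] recently proved comparison for all actions of amenable groups on zero-dimensional spaces. Together these results settle essentially free actions in dimension zero. Two problems remained.

*Positive dimension.* On finite-dimensional spaces, almost finiteness is known for all **free** actions [GL], and for minimal topologically free actions of groups of polynomial growth [G+]. The free case uses the reduction to dimension zero of Kerr and Szabó [KS]. The introduction of [G+] points out that this reduction is not available for essentially free actions, and that it is unclear how to proceed.

*Actions that are not essentially free.* Joseph [J] constructed topologically free amenable odometers that are not essentially free, and hence not almost finite. Their crossed products are nevertheless $\mathcal Z$-stable [G+]; see also [HW]. For nonamenable groups, every amenable minimal topologically free Cantor action has a classifiable crossed product, by Liu, Ma and Wu [LMW]; see Elek and Timár [ET] for free actions. On the Cantor set, the remaining case was therefore that of minimal topologically free actions of amenable groups that are not essentially free. To my knowledge, no example with a non-$\mathcal Z$-stable crossed product was known. The examples of Giol and Kerr [GK] live on infinite-dimensional spaces.

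### New results

**Theorem A.** *Let a countably infinite amenable group act on a compact metrizable space $X$ that is finite-dimensional, or more generally a countable union of finite-dimensional closed sets.*

1. *If there are no finite orbits, the action has comparison and the small boundary property.*
2. *The action is almost finite if and only if it is essentially free.*

Minimality is not assumed. Part 2 contains the almost finiteness theorems of [OS] and removes freeness from the finite-dimensional theorem of [GL].

**Theorem B.** *There is a 3-generated elementary amenable group $G$ with the following property. For every $\varepsilon\in(0,1/4]$ there is a topologically free odometer $X=\varprojlim G/\Gamma_n$, with invariant probability measure $\mu$ and crossed product $A=C(X)\rtimes G$, such that:*

1. *$\bigcap_n\Gamma_n=\{1\}$, and $\Gamma_n$ maps onto a free abelian group of rank at least $2(1-\varepsilon)[G:\Gamma_n]$.*
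2. *There is a projection $p\in M_2(A)$ with $(\operatorname{Tr}\otimes\tau)(p)=1$ for every tracial state $\tau$, such that $[p]-[1_U]\notin K_0(A)^+$ for every clopen set $U$ with $\mu(U)>\varepsilon$.*
3. *$A$ is simple, separable, unital and nuclear. The group $K_0(A)$ is not weakly unperforated, $A$ is not $\mathcal Z$-stable, and $A$ has infinite nuclear dimension.*

These actions are equicontinuous and uniquely ergodic, and they have comparison and the small boundary property. Theorem B shows that no weakening of almost finiteness can both imply $\mathcal Z$-stability and hold for all topologically free amenable odometers.

The *rank gradient* of a chain is $\lim_n(d(\Gamma_n)-1)/[G:\Gamma_n]$, where $d$ is the minimal number of generators. For a 3-generated group it is at most $2$. Theorem B(1) immediately gives the following.

**Corollary C.** *There is a 3-generated amenable group having chains with trivial intersection whose rank gradients are arbitrarily close to $2$.*

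This answers [AJN, Question 2] in the negative; see also the related question in [AN]. For infinite amenable groups, the rank gradient is known to vanish for normal chains with trivial intersection [AJN], and whenever the group is finitely presented [AT].

### Sources of ideas, and scope

Theorem A takes the zero-dimensional theorem of [GL] as input. The general position argument in Lemma 2.3 goes back to Lindenstrauss [L]. Absorbing boundaries into small open sets is an idea used in [KS]. It was developed without freeness by Geffen, Hua and Kranz [GHK]. In finite dimension, the small boundary property was already known for essentially free actions [G+] and for minimal actions [GHK].

Theorem B is independent of Theorem A. It uses Villadsen's Chern class obstruction [V], and Joseph's idea of multiplying finite actions in which a subgroup fixes most points. The definition of $G$ is inspired by the (locally nilpotent)-by-cyclic groups of [OOS]. The new mechanism is Lemma 3.2, which produces high-dimensional tori from the stabilizers of an action on a zero-dimensional space.

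We do not prove Theorem A(2) for arbitrary spaces with the small boundary property.

## 2. Proof of Theorem A

We quote two dynamical results.

**(GL)** [GL, Theorem A(i)]. Let a countably infinite amenable group act on a compact zero-dimensional space. Let $O',P'$ be clopen sets with $\nu(O')<\nu(P')$ for all invariant probability measures $\nu$. Then there is a finite clopen partition $O'=\bigsqcup_{g\in F}C_g$, with $F\subset G$, such that the $gC_g$ are pairwise disjoint subsets of $P'$.

**(AFM)** [G+, second theorem of the introduction]. An essentially free action of a countably infinite amenable group on a compact metric space with the small boundary property is almost finite in measure. That is, for all $R$, $\delta$ and $\eta>0$, there is an open castle satisfying (AF1) whose complement has measure less than $\eta$ for all $\mu\in\mathcal M$.

We also use three classical facts about separable metric spaces [E, HuW].

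- **(D1)** A countable union of closed subsets of dimension at most $d$ has dimension at most $d$.
- **(D2)** Let $S\subset X$ have dimension at most $0$, and let $K\subset U$ with $K$ closed and $U$ open. Then there is an open $O$ with $K\subset O\subset\overline O\subset U$ and $\partial O\cap S=\emptyset$.
- **(D3)** If $D$ is compact and $\dim D\le d$, every continuous map $D\to\mathbb R^{d+1}$ is a uniform limit of continuous maps that omit $0$.

Throughout this section, $X=\bigcup_nY_n$ with $Y_n$ closed and nonempty, and $d_n=\dim Y_n<\infty$. Inequalities involving $\mu$ are meant for all $\mu\in\mathcal M$.

**Lemma 2.1.** *Let $K$ be closed and $V$ open.*

*(a) If $\mu(K)<\mu(V)$, there are an open $K'\supset K$ and a closed $V'\subset V$ with $\mu(K')<\mu(V')$.*

*(b) If $K$ is null and $\eta>0$, then $K$ has a closed neighbourhood $C$ with $\mu(C)<\eta$.*

*(c) If $\mu(V)>0$, then $\inf_{\mu\in\mathcal M}\mu(V)>0$.*

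*Proof.* As a function of $\mu$, the measure of a closed set is upper semicontinuous and that of an open set is lower semicontinuous. Compactness of $\mathcal M$ gives (c).

Put $K_j=\{x:\operatorname{dist}(x,K)\le1/j\}$ and $V_j=\{x:\operatorname{dist}(x,X\setminus V)>1/j\}$. In (a), the sets $\{\mu:\mu(K_j)<\mu(V_j)\}$ are open, increase with $j$, and cover $\mathcal M$. So one of them equals $\mathcal M$. Take $K'=\operatorname{int}K_j$ and $V'=\overline{V_j}$. For (b), argue in the same way with $\{\mu:\mu(K_j)<\eta\}$. ∎

**Lemma 2.2.** *$X$ is a countable union of $G$-invariant subsets of dimension at most $0$.*

*Proof.* By (D1), each $GY_n$ is finite-dimensional. So it suffices to show that an invariant subset $S$ of dimension at most $d$ is a finite union of invariant subsets of dimension at most $0$. We use induction on $d$, the case $d=0$ being trivial.

Choose a countable base of $S$ whose members have boundaries in $S$ of dimension at most $d-1$. Let $S'$ be the union of all translates of these boundaries. Then $S'$ is invariant, and $\dim S'\le d-1$ by (D1). The base restricts to a clopen base of the invariant set $S\setminus S'$. Apply the induction hypothesis to $S'$. ∎

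**Lemma 2.3.** *Suppose there are no finite orbits. If $K\subset U$ with $K$ closed and $U$ open, there is an open $O$ with $K\subset O\subset\overline O\subset U$ and $\partial O$ null.*

*Proof.* Fix a countable base of $X$. Consider the countably many tuples $(n,D,g_0,\dots,g_{d_n})$ in which $D$ is the intersection of $Y_n$ with the closure of a basic set, and the sets $g_iD$ are pairwise disjoint. For each tuple, consider the set of $f\in C(X,\mathbb R)$ such that
$$x\mapsto\big(f(g_0x),\dots,f(g_{d_n}x)\big)$$
does not take the value $0$ on $D$.

This set is open. It is also dense. Indeed, (D3) gives a small perturbation of the displayed map that omits $0$. Since the $g_iD$ are disjoint, Tietze's theorem shows that this perturbation comes from a small perturbation of $f$.

By Baire's theorem there is an $f$ in all these sets with $f>0$ on $K$ and $f<0$ on $X\setminus U$. Put $O=\{f>0\}$ and $Z=f^{-1}(0)$, so that $\partial O\subset Z$. If $x\in Y_n$, then $Z$ contains at most $d_n$ points of $Gx$. Otherwise $d_n+1$ distinct such points, together with a small basic neighbourhood of $x$, would give a tuple contradicting the choice of $f$.

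Thus $Z$ meets each orbit in a finite set. Let each $x\in GZ$ distribute one unit of mass equally among the points of $Z\cap Gx$. Every point of $Z$ receives infinite mass, because orbits are infinite. For an invariant measure, the mean mass sent equals the mean mass received. Hence $Z$ is null. ∎

**Lemma 2.4.** *Let $O,P$ be open with $\mu(\overline O)<\mu(P)$. There are finite sets $F,W\subset G$ and pairwise disjoint open sets $U_g$, $g\in F$, such that, with $Z=W^{-1}(\partial O\cup\partial P)$:*

- *$\bigcup_gU_g=O\setminus Z$, and $\partial U_g\subset Z$ for each $g$;*
- *the sets $gU_g$ are pairwise disjoint subsets of $P$.*

*Proof.* Define $\kappa:X\to(\{0,1\}^2)^G$ by $\kappa(x)(h)=(1_O(hx),1_P(hx))$. This map need not be continuous, but it is equivariant for the shift $(gy)(h)=y(hg)$. Let $Y=\overline{\kappa(X)}$. Let $O'$ and $P'$ be the clopen subsets of $Y$ on which the first, respectively second, coordinate of $y(1)$ equals $1$.

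Let $\widetilde Y\subset X\times Y$ be the closure of the graph of $\kappa$. It is invariant and projects onto $Y$. For $(x,y)\in\widetilde Y$,
$$y\in O'\Rightarrow x\in\overline O,\qquad x\in P\Rightarrow y\in P'.$$
By amenability, every invariant probability measure $\nu$ on $Y$ lifts to one on $\widetilde Y$. If $\mu$ is the marginal of the lift on $X$, then
$$\nu(O')\le\mu(\overline O)<\mu(P)\le\nu(P').$$

So (GL) gives a partition $O'=\bigsqcup_{g\in F}C_g$. Membership in the sets $C_g$ depends only on the coordinates in some finite set $W$. Therefore the indicator function of $\kappa^{-1}(C_g)$ is locally constant on the open set $X\setminus Z$. The sets $U_g=\kappa^{-1}(C_g)\setminus Z$ have the required properties. ∎

The next statement replaces the topological small boundary property used in the free case.

**Proposition 2.5.** *If $K$ is closed and null, and $V$ is open with $\mu(V)>0$, then $K\prec V$.*

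*Proof.* Write $X=\bigcup_{n\ge1}X_n$ as in Lemma 2.2. We construct open sets $V=V_0\supset V_1\supset\cdots$ with $\mu(V_n)>0$. For each $n$ we also construct finitely many open sets $U_{n,g}$ that cover $K\cap X_n$ and whose translates $gU_{n,g}$ are pairwise disjoint subsets of $V_{n-1}\setminus V_n$.

Suppose $V_{n-1}$ is given. By Lemma 2.1(c), $\eta=\inf_\mu\mu(V_{n-1})$ is positive. By Lemma 2.1(a) and (D2), there are open sets $O\supset K$ and $P\subset V_{n-1}$, with $\mu(\overline O)<\mu(P)$, whose boundaries miss $X_n$. Apply Lemma 2.4. Since $X_n$ is invariant, $Z$ misses $X_n$. So the sets $U_g$, $g\in F$, cover $K\cap X_n$.

Now that $F$ is fixed, Lemma 2.1(b) gives a closed neighbourhood $C$ of $K$ with $\mu(C)<\eta/(|F|+1)$. Set
$$U_{n,g}=U_g\cap\operatorname{int}C,\qquad V_n=V_{n-1}\setminus FC.$$
Then $\mu(V_n)>0$, and the induction step is complete.

The sets $U_{n,g}$ cover $K$, and all the translates $gU_{n,g}$ are pairwise disjoint subsets of $V$. A finite subcover shows that $K\prec V$. ∎

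**Proof of Theorem A(1).** Lemma 2.3 gives the small boundary property. Let $K$ be closed and $V$ open, with $\mu(K)<\mu(V)$. By Lemmas 2.1(a) and 2.3, there are open sets $O\supset K$ and $P\subset V$ with null boundaries and $\mu(\overline O)<\mu(P)$.

Apply Lemma 2.4. The set $Z$ is closed and null. The open set $V^*=V\setminus\bigcup_gg\overline{U_g}$ satisfies
$$\mu(V^*)\ge\mu(V)-\sum_g\mu(U_g)\ge\mu(V)-\mu(O)>0.$$
By Proposition 2.5, $Z\prec V^*$. Since $K\subset Z\cup\bigcup_gU_g$, it follows that $K\prec V$. ∎

**Proof of Theorem A(2).** Suppose the action is essentially free. A finite orbit would carry an invariant probability measure and have nontrivial stabilizers, so there is none. Thus part 1 applies.

Given $R,\delta,n$, use (AFM) to obtain a castle satisfying (AF1) whose complement has measure less than $1/(4n)$. Since $G$ is infinite, by requiring more invariance we may assume that $|S_i|\ge2n$ for all $i$. Choose $S_i'\subset S_i$ with $|S_i|/(2n)\le|S_i'|<|S_i|/n$. Then
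$$\mu\Big(\bigcup_iS_i'V_i\Big)\ge\frac1{2n}\Big(1-\frac1{4n}\Big)>\frac1{4n},$$
and comparison gives (AF2).

The converse is well known. Given $g\ne1$, take a castle for $R=\{g\}$, $\delta$ and $n$. A level $sV_i$ with $gs\in S_i$ contains no fixed point of $g$. Hence $\mu(\operatorname{Fix}(g))\le\delta+1/n$, and $\delta$ and $n$ are arbitrary. ∎

## 3. The group and its odometers

For a group $H$, write $H^{(0)}=H$ and $H^{(k+1)}=[H^{(k)},H^{(k)}]$. An *interval* is a nonempty finite set of consecutive integers.

### The group

Let $L=\mathbb Z^2$ and $\Lambda=L*\langle t\rangle$, where $t$ has infinite order. Let $h:\Lambda\to\mathbb Z$ be the homomorphism that kills $L$ and sends $t$ to $1$. For $l\in L$ and $i\in\mathbb Z$, put $l_i=t^{-i}lt^i$. These elements generate $M=\ker h$. For an interval $I$, put
$$M_I=\langle\, l_i: l\in L,\ i\in I\,\rangle.$$
Note that $t^iM_It^{-i}=M_{I-i}$.

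**Definition.** A $\Lambda$-set is *admissible* if $M_I^{(|I|)}$ acts trivially on it for every interval $I$. A point of an admissible set is *slack* if it is fixed by $M_I^{(|I|-1)}$ for every interval $I$ containing $0$.

Taking $I=\{0\}$ shows that $L$ fixes every slack point. A product of admissible sets is admissible, and a tuple of slack points is slack.

Let $N$ be the normal subgroup of elements of $\Lambda$ that act trivially on every finite admissible set, and define
$$G=\Lambda/N.$$
This group is 3-generated, and every finite admissible set is a $G$-set.

The sets $\mathbb Z/T\mathbb Z$, with $\Lambda$ acting through $h$, are admissible. So $N\subset M$, and $G$ is an extension of $\mathbb Z$ with kernel $M/N$. Since $M_I^{(|I|)}\subset N$ for every $I$, the group $M/N$ is locally solvable. Hence $G$ is infinite and elementary amenable.

### Finite actions with many slack points

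**Lemma 3.1.** *Let $w\in\Lambda\setminus N$ and $\delta>0$. For every sufficiently large integer $T$ there is a finite transitive admissible set $E$ such that $w$ acts nontrivially, $t^T$ acts trivially, and at least $(1-\delta)|E|$ points are slack.*

*Proof.* If $w\notin M$, take $E=\mathbb Z/T\mathbb Z$ with $T>|h(w)|$. All its points are slack.

Otherwise $w\in M_J$ for some interval $J$. Put $m=|J|$. Choose a finite admissible set on which $w$ acts nontrivially, and let $\theta$ be its permutation representation. The finite group $Q=\theta(M_J)$ satisfies $Q^{(m)}=1$.

Let $T\ge2m$. For $j\in\mathbb Z/T\mathbb Z$, define a homomorphism $\theta_j:L\to Q$ by
$$\theta_j(l)=\begin{cases}\theta(l_i)&\text{if }j\equiv i \pmod T\text{ for some }i\in J,\\ 1&\text{otherwise.}\end{cases}$$
Let $\Lambda$ act on $E=\mathbb Z/T\mathbb Z\times Q$ by
$$t(j,q)=(j+1,q),\qquad l(j,q)=(j,\theta_j(l)q).$$
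Then $t^T$ acts trivially, and
$$l_i(j,q)=(j,\theta_{j+i}(l)q).$$
On the fibre $\{0\}\times Q$, the group $M_J$ acts by left multiplication through $\theta$. So $w$ acts nontrivially and $E$ is transitive. On every fibre, $M$ acts through a subgroup of $Q$, so $M^{(m)}$ acts trivially on $E$.

*Admissibility.* The last observation handles intervals with $|I|\ge m$. Let $|I|<m$ and $j\in\mathbb Z$. Since $T\ge2m$, the interval $j+I$ meets at most one of the translates $J+kT$, $k\in\mathbb Z$. So $M_I$ acts on the fibre over $j$ either trivially or through $\theta(M_{J'})$, for an interval $J'\subset J$ with $|J'|\le|I|$. The latter group has derived length at most $|J'|$, because $\theta$ is admissible.

*Slack points.* For all but at most $3m$ residues $j$, the interval $j+[-m,m]$ misses $J+T\mathbb Z$. Fix such a $j$ and an interval $I\ni0$. If $|I|\le m$, then $M_I$ acts trivially on the fibre over $j$. If $|I|>m$, then $M_I^{(|I|-1)}\subset M^{(m)}$ acts trivially. So every point of this fibre is slack. It now suffices to require also that $T\ge3m/\delta$. ∎

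### Independent coordinates at slack points

At a slack point, one step of the permitted derived length is unused. We use that step to attach an independent copy of $L$ to each such point.

**Lemma 3.2.** *Let $\Omega$ be a finite admissible set and $D$ its set of slack points. Put $H=\bigoplus_{x\in D}L$, written additively. Let $e_x:L\to H$ be the coordinate inclusion for $x\in D$, and put $e_y=0$ for $y\in\Omega\setminus D$. Then there is a map $c:G\times\Omega\to H$ such that*
$$c(gg',y)=c(g,g'y)+c(g',y),\qquad c(l,y)=e_y(l)$$
*for all $g,g'\in G$, $l\in L$ and $y\in\Omega$.*

*Proof.* Since $L$ fixes $D$ pointwise, and hence preserves its complement, the formulas
$$t(y,v)=(ty,v),\qquad l(y,v)=(ly,\,v+e_y(l))$$
define an action of $\Lambda$ on $\Omega\times H$. It commutes with translation by $H$, and
$$l_i(y,v)=(l_iy,\,v+e_{t^iy}(l)).$$

We claim that this action is admissible. Let $I$ be an interval, $m=|I|$, and let $\mathcal O\subset\Omega$ be an $M_I$-orbit. There are two cases.

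*Case 1: $t^i\mathcal O\cap D=\emptyset$ for all $i\in I$.* Then $M_I$ acts on $\mathcal O\times H$ in the first coordinate only. Since $\Omega$ is admissible, $M_I^{(m)}$ acts trivially there.

*Case 2: $t^iy\in D$ for some $y\in\mathcal O$ and $i\in I$.* Since $0\in I-i$, the group $M_{I-i}^{(m-1)}$ fixes $t^iy$. So $M_I^{(m-1)}$ fixes $y$. Being normal in $M_I$, it fixes every point of $\mathcal O$. It therefore acts by translations on each fibre $\{y'\}\times H$ with $y'\in\mathcal O$. Translations commute, so $M_I^{(m)}$ acts trivially on $\mathcal O\times H$.

This proves the claim. Consequently, each finite quotient $\Omega\times H/kH$ with $k\ge1$ is admissible, and $N$ acts trivially on it. Since $\bigcap_kkH=0$, the group $N$ acts trivially on $\Omega\times H$.

So $G$ acts on $\Omega\times H$. Define $c$ by $g(y,v)=(gy,\,v+c(g,y))$. ∎

### The odometer, and the proof of Theorem B(1)

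Fix $\varepsilon\in(0,1/4]$. Let $w_1,w_2,\dots$ list the elements of $\Lambda\setminus N$, each infinitely often. Apply Lemma 3.1 to $w_n$ and $\delta=2^{-n}\varepsilon$, using pairwise distinct primes $T_n$. This gives finite $G$-sets $E_n$, each with at least two points. Put
$$\Omega_n=E_1\times\dots\times E_n,\qquad X=\prod_{n\ge1}E_n,$$
with the diagonal actions. The set $D_n$ of slack points of $\Omega_n$ satisfies
$$|D_n|\ge|\Omega_n|\prod_{j\le n}(1-2^{-j}\varepsilon)\ge(1-\varepsilon)|\Omega_n|.\tag{1}$$

*Each $\Omega_n$ is transitive.* We use induction on $n$. The stabilizer in $\Lambda$ of a slack point of $E_n$ contains $L$ and $t^{T_n}$. On $\Omega_{n-1}$, the order of $t$ divides $T_1\cdots T_{n-1}$, so it is prime to $T_n$. This stabilizer therefore induces the same permutation group on $\Omega_{n-1}$ as $\Lambda$ does, and so it is transitive there. Since $E_n$ is transitive, so is $\Omega_n$.

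*The action on $X$ is topologically free.* Each $g\ne1$ acts nontrivially on infinitely many factors $E_n$. So $\operatorname{Fix}(g)$ contains no cylinder set.

By Baire's theorem, some $\xi\in X$ has trivial stabilizer. Let $\xi_n$ be its image in $\Omega_n$, and let $\Gamma_n\le G$ be the stabilizer of $\xi_n$. The chain $(\Gamma_n)$ is strictly decreasing, has trivial intersection, and satisfies $X\cong\varprojlim G/\Gamma_n$. The unique invariant probability measure $\mu$ projects to the uniform measure on each $\Omega_n$.

Apply Lemma 3.2 to $\Omega_n$. The map $c(\cdot,\xi_n):\Gamma_n\to H\cong\mathbb Z^{2|D_n|}$ is a homomorphism. If $x=g\xi_n\in D_n$ and $l\in L$, then $g^{-1}lg\in\Gamma_n$, and
$$c(g^{-1}lg,\xi_n)=c(g^{-1},x)+c(l,x)+c(g,\xi_n)=e_x(l).$$
So this homomorphism is onto. Together with (1), this proves Theorem B(1) and Corollary C. ∎

## 4. Perforation in the crossed product

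Let $A=C(X)\rtimes G$, with canonical unitaries $u_g$. Full and reduced crossed products agree because $G$ is amenable. The subalgebras $A_n=C(\Omega_n)\rtimes G$ increase and have dense union in $A$.

The homomorphism $L\to G$ induces a unital $*$-homomorphism
$$\iota:C(\mathbb T^2)=C^*(L)\to A,$$
whose image lies in every $A_n$. Pull back the tautological line bundle on $\mathbb{CP}^1$ along a degree one map $\mathbb T^2\to\mathbb{CP}^1$. This gives a rank one projection $\beta\in M_2(C(\mathbb T^2))$. The first Chern class $\alpha$ of its line bundle $\lambda$ generates $H^2(\mathbb T^2;\mathbb Z)$. Put
$$p=\iota(\beta)\in M_2(A).$$
Since $\operatorname{Tr}\beta$ is the constant function $1$, we have $(\operatorname{Tr}\otimes\tau)(p)=1$ for every tracial state $\tau$ on $A$.

**Lemma 4.1.** *Let $B_n=(\mathbb T^2)^{D_n}$. There is a unital $*$-homomorphism $\pi_n:A_n\to M_{|\Omega_n|}(C(B_n))$ such that:*

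*(a) for $U\subset\Omega_n$, the projection $\pi_n(1_U)$ is constant of rank $|U|$;*

*(b) the vector bundle defined by $\pi_n(p)$ has rank $|\Omega_n|$, and its Chern class $c_{|D_n|}$ is nonzero.*

*Proof.* Drop the index $n$, and take $H$ and $c$ from Lemma 3.2. Identify $C^*(H)$ with $C(B)$, and write $z^v$ for the unitary corresponding to $v\in H$. Using matrix units $\mathsf E_{y,y'}$ indexed by $\Omega$, set
$$\pi(f)=\sum_yf(y)\mathsf E_{y,y}\quad(f\in C(\Omega)),\qquad \pi(u_g)=\sum_yz^{c(g,y)}\mathsf E_{gy,y}.$$
By the cocycle identity, $g\mapsto\pi(u_g)$ is a unitary representation of $G$. The pair is covariant, so it defines a $*$-homomorphism on $C(\Omega)\rtimes G$. Property (a) is clear.

For $l\in L$, the matrix $\pi(u_l)$ is the direct sum of $\operatorname{diag}(z^{e_x(l)})_{x\in D}$ and a constant permutation matrix on $\Omega\setminus D$. Therefore, for $\varphi\in C(\mathbb T^2)$,
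$$\pi(\iota(\varphi))=\operatorname{diag}(\varphi\circ\operatorname{pr}_x)_{x\in D}\oplus\rho(\varphi).$$
Here $\operatorname{pr}_x:B\to\mathbb T^2$ are the coordinate projections, and $\rho$ is a representation of $C(\mathbb T^2)$ by constant matrices. It is unitarily equivalent to a sum of $|\Omega|-|D|$ point evaluations. So $\pi(p)$ defines the bundle
$$\bigoplus_{x\in D}\operatorname{pr}_x^*\lambda\ \oplus\ \mathbb C^{|\Omega|-|D|}.$$
This bundle has rank $|\Omega|$ and total Chern class $\prod_{x\in D}(1+\operatorname{pr}_x^*\alpha)$. Thus $c_{|D|}=\prod_{x\in D}\operatorname{pr}_x^*\alpha$, which is nonzero by the Künneth formula. ∎

**Proof of Theorem B(2).** Let $U$ be clopen with $\mu(U)>\varepsilon$, and suppose that $[p]-[1_U]\in K_0(A)^+$. Ordered $K_0$ is continuous under inductive limits. So for some $n$ we have $1_U\in C(\Omega_n)$ and
$$[p]=[1_U]+[r]\quad\text{in }K_0(A_n),$$
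where $r$ is a projection in a matrix algebra over $A_n$.

Apply $\pi_n$. The projection $\pi_n(1_U)$ defines a trivial bundle of rank $\mu(U)|\Omega_n|$. Chern classes depend only on the $K$-theory class, and are unchanged by adding trivial bundles. So the bundle of $\pi_n(r)$ has the same Chern classes as that of $\pi_n(p)$. In particular, its class $c_{|D_n|}$ is nonzero. However, by (1), its rank is
$$(1-\mu(U))|\Omega_n|<(1-\varepsilon)|\Omega_n|\le|D_n|.$$
Chern classes vanish above the rank, so this is a contradiction. ∎

**Proof of Theorem B(3).** The algebra $A$ is separable and unital, and it is nuclear because $G$ is amenable. It is simple because the action is minimal and topologically free [AS].

A complex vector bundle of rank two over $\mathbb T^2$ has a nowhere vanishing section. Hence $1\precsim\beta\oplus\beta$, and so $1_A\precsim p\oplus p$. Here $\precsim$ denotes Murray–von Neumann subequivalence.

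Let $U$ be a union of $\lfloor|\Omega_n|/3\rfloor$ cylinders of level $n$, with $n$ so large that $\mu(U)>1/4\ge\varepsilon$. All cylinders of level $n$ are translates of each other. Together with part 2, this gives
$$1_U\oplus1_U\oplus1_U\precsim1_A\precsim p\oplus p,\qquad 1_U\not\precsim p.\tag{2}$$

The class $\zeta=[p]-[1_U]$ is not positive, by part 2. By (2), $2\zeta$ is positive. It is nonzero, since the trace induced by $\mu$ takes the value $2(1-\mu(U))>0$ on it. So $K_0(A)$ is not weakly unperforated.

For projections, Cuntz subequivalence agrees with Murray–von Neumann subequivalence. So (2) also shows that the Cuntz semigroup of $A$ is not almost unperforated. The Cuntz semigroup of a $\mathcal Z$-stable C\*-algebra is almost unperforated [R, Theorem 4.5], so $A$ is not $\mathcal Z$-stable.

Finally, every simple separable unital infinite-dimensional C\*-algebra of finite nuclear dimension is $\mathcal Z$-stable [W]. Hence $A$ has infinite nuclear dimension. ∎

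## References

[AJN] M. Abért, A. Jaikin-Zapirain, N. Nikolov, *The rank gradient from a combinatorial viewpoint*, arXiv:math/0701925.

[AN] M. Abért, N. Nikolov, *Rank gradient, cost of groups and the rank versus Heegaard genus problem*, arXiv:math/0701361.

[AS] R. Archbold, J. Spielberg, *Topologically free actions and ideals in discrete C\*-dynamical systems*, Proc. Edinburgh Math. Soc. 37 (1994).

[AT] M. Abért, L. M. Tóth, *Uniform rank gradient, cost and local-global convergence*, arXiv:1710.10431.

[E] R. Engelking, *Theory of Dimensions, Finite and Infinite*, Heldermann, 1995.

[ET] G. Elek, Á. Timár, *The almost finite–purely infinite dichotomy for minimal amenable ample groupoids*, arXiv:2610.06713.

[G+] E. Gardella, S. Geffen, R. Gesing, G. Kopsacheilis, P. Naryshkin, *Essential freeness, allostery and $\mathcal Z$-stability of crossed products*, arXiv:2405.04343.

[GHK] S. Geffen, S. Hua, J. Kranz, *Dynamical comparison for local homeomorphisms*, arXiv:2608.13000.

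[GK] J. Giol, D. Kerr, *Subshifts and perforation*, J. Reine Angew. Math. 639 (2010).

[GL] E. Glasner, C. Liu, *Comparison and almost finiteness for actions of amenable groups*, arXiv:2609.23702.

[HuW] W. Hurewicz, H. Wallman, *Dimension Theory*, Princeton University Press, 1941.

[HW] I. Hirshberg, J. Wu, *Long thin covers and nuclear dimension*, preprint (2023).

[J] M. Joseph, *Amenable wreath products with non almost finite actions of mean dimension zero*, Trans. Amer. Math. Soc. 377 (2024).

[K] D. Kerr, *Dimension, comparison, and almost finiteness*, J. Eur. Math. Soc. 22 (2020).

[KS] D. Kerr, G. Szabó, *Almost finiteness and the small boundary property*, Comm. Math. Phys. 374 (2020).

[L] E. Lindenstrauss, *Lowering topological entropy*, J. Anal. Math. 67 (1995).

[LM] K. Li, X. Ma, *Non-free almost finite actions for locally finite-by-virtually $\mathbb Z$ groups*, arXiv:2311.00649.

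[LMW] C. Liu, X. Ma, J. Wu, *Groupoid strict comparison for ample groupoids: fiberwise supramenability and topological amenability*, arXiv:2610.08511.

[OOS] A. Olshanskii, D. Osin, M. Sapir, *Lacunary hyperbolic groups*, Geom. Topol. 13 (2009).

[OS] E. Ortega, E. Scarparo, *Almost finiteness and homology of certain non-free actions*, arXiv:2007.02329.

[R] M. Rørdam, *The stable and the real rank of $\mathcal Z$-absorbing C\*-algebras*, Internat. J. Math. 15 (2004).

[V] J. Villadsen, *Simple C\*-algebras with perforation*, J. Funct. Anal. 154 (1998).

[W] W. Winter, *Nuclear dimension and $\mathcal Z$-stability of pure C\*-algebras*, Invent. Math. 187 (2012).
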